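\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title{$q$-Steiner Systems Exist in Linear Dimension\\ over Every Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $t$ there is a constant $C(t)$ such that a $q$-Steiner system $S_q[t,k,n]$ exists whenever the divisibility conditions hold and $n\ge C(t)k$. The constant depends neither on $q$ nor on $k$. For each $t$ this settles the existence problem, over all finite fields at once, for all but finitely many pairs $(k,n)$. In particular, $q$-analogs of projective planes of every large order exist for every $q$.
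\end{abstract}

\section{Introduction}

Let $1\le t<k<n$. A \emph{$q$-Steiner system} $S_q[t,k,n]$ is a collection of $k$-subspaces of $\F_q^n$, called \emph{blocks}, which covers every $t$-subspace exactly once. Counting the blocks through a $j$-subspace gives necessary conditions on Gaussian coefficients:
\[
\gauss{k-j}{t-j}\ \text{ divides }\ \gauss{n-j}{t-j}\qquad(0\le j<t).
\]
Parameters satisfying them are called \emph{admissible}. For $t=1$ the condition is $k\mid n$, and the classical spreads show that it is sufficient.

These systems are the perfect packings among the subspace codes of Koetter and Kschischang \cite{KK08}. The largest size $A_q(n,2(k-t+1),k)$ of a code of $k$-subspaces with subspace distance $2(k-t+1)$ is at most $\gauss nt/\gauss kt$, with equality precisely if an $S_q[t,k,n]$ exists.

Metsch \cite{Met99} conjectured that there are no examples with $t\ge2$. Braun and Wassermann \cite{BW12} refuted this by finding systems $S_2[2,3,13]$ with a computer; see also their paper with Etzion, \"Osterg\aa rd and Vardy \cite{BEOVW16}.

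The strongest general result is due to Keevash, Sah and Sawhney \cite{KSS}. They proved that for fixed $q$ and $k$, admissibility suffices once $n$ exceeds some $n_0(q,k)$. Since the threshold depends on $q$, this gives no triple $(t,k,n)$ with $t\ge2$ that works for all fields. It also does not reach the smallest admissible $n$ for a given $k$. For $t=2$ these are the \emph{$q$-analogs of projective planes} $S_q[2,s+1,s^2+s+1]$ of order $s\ge2$. To our knowledge none has been found, for any $s$ or $q$. The case $s=2$ is the $q$-Fano plane; see \cite{Kur26} for its present status.

There is a reason not to expect such systems from a random process. The main term of the counting formula in \cite{KSS} is a power of $\gauss{n-t}{k-t}/\exp(\gauss kt-1)$, and this quotient tends to $0$ when $q$ grows with $t,k,n$ fixed.

We therefore build almost all blocks from lifted Gabidulin codes \cite{Del78,Gab85,ES13}. The central step is a $q$-analog of the block spreading of Wilson and Blanchard \cite{Wil74,Bla95}. It shows that a dense divisible family of $t$-subspaces becomes decomposable after it is lifted by a few extra dimensions. The subspaces meeting these extra dimensions are then treated by exchange arguments in the style of Keevash \cite{Kee14,Kee24}.

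The next section carries this out for all admissible $n\ge C(t)k$ and ends with the main result, Theorem~\ref{thm:main}. The proof uses no earlier existence theorem for designs. We do not compute $C(t)$, and the $q$-Fano plane remains open.

\section{The Construction of $S_q[t,k,n]$}

\subsection{Notation and random choices}

Fix $t$ and let $p$ be the characteristic of $\F_q$. Let $m\ge k$ be an integer with $m>t$, and put $Q=q^m$. All vector spaces have dimension at most $Q$. Constants, including those in $O(\cdot)$, depend only on $t$ and on constants fixed before. They never depend on $q$, $k$, $m$ or the ambient dimension. A subspace is \emph{small} if its dimension is $O(m)$. Subspaces are \emph{disjoint} if they meet in $0$.

Until the end of Section~\ref{sec:lift} we use a strength $r$ with $1\le r\le t$, and any block dimension $k$ with $r<k\le m$. Put $\kappa=\gauss kr\le Q^t$. We identify sets and signed multisets of subspaces with formal sums. The \emph{boundary} $\partial B$ of a block $B$ is the sum of its $r$-subspaces. A set $D$ of blocks is a \emph{packing} if $\partial D$ is a set, and it then \emph{decomposes} $\partial D$.

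The \emph{degree} of a combination $y$ of $r$-subspaces at a subspace $R$ is the sum of the coefficients $y_T$ with $T\supseteq R$. We call $y$ \emph{divisible} if for all $j\le r$ its degrees at $j$-subspaces are multiples of $d_j=\gauss{k-j}{r-j}$. Boundaries are divisible. Note that $d_j$ is prime to $p$.

Given a surjective linear map $W\to U$, a \emph{lift} of $X\subseteq U$ is a subspace of $W$ mapped bijectively onto $X$. Replacing each term of $y$ by the sum of its lifts gives a vector $\tilde y$. Its degrees at lifts are those of $y$ times powers of $q$, and its other degrees vanish. So $\tilde y$ is divisible if and only if $y$ is.

If $\dim B\le\dim E$, identify $E$ with a field and embed $B$ in it linearly. The \emph{Gabidulin code} $C_r(B,E)$ consists of the maps $x\mapsto\sum_{j<r}a_jx^{q^j}$ with $a_j\in E$. A nonzero codeword has a kernel of dimension less than $r$. Hence each linear map from an $r$-subspace of $B$ to $E$ extends to exactly one codeword. Thus the graphs of the maps in any coset $f+C_r(B,E)$ decompose the set of lifts of $\partial B$ in $B\oplus E$. We call this \emph{plain lifting}. Any one lift of $B$ can be prescribed in it. The difference of two cosets, viewed as sets of blocks, has boundary zero and is called a \emph{trade}.

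A family $\cF$ of nonzero subspaces of $U$, of dimensions at most $t$, is \emph{$\varepsilon$-bounded} if for every subspace $R$ at most $\varepsilon|U|$ vectors $v\notin R$ satisfy $R+\langle v\rangle\in\cF$. A tuple $\mathbf v$ of vectors is \emph{generic} for $X$ and $\cF$ if it is independent modulo $X$ and every member of $\cF$ inside $X+\langle\mathbf v\rangle$ lies in $X$.

Let $X$ be small and let $\mathbf v$ be a uniformly random tuple of length $O(m)$. For $\varepsilon$-bounded $\cF$ and $\dim J\le t$ we have
\begin{align}
\Pr[\mathbf v\text{ is not generic}]&\le Q^{O(1)}(\varepsilon+1/|U|),\label{eq:gen}\\
\Pr[J\subseteq X+\langle\mathbf v\rangle]&\le Q^{O(1)}|U|^{\dim(J\cap X)-\dim J}.\label{eq:hit}
\end{align}
For \eqref{eq:gen}, add one vector $v$ at a time. A new member of $\cF$ has the form $R+\langle v+x\rangle$, with $Q^{O(1)}$ choices for $R$ and $x$ in the previous span. For \eqref{eq:hit}, express a basis of $J$ modulo $J\cap X$ in terms of $X$ and $\mathbf v$, and sum over the $Q^{O(1)}$ choices of coefficients.

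We use Chernoff's bounds, mostly in the following form. If indicator variables have conditional probabilities bounded by numbers with sum $\mu$, then their sum is at least $s\ge6\mu$ with probability at most $2^{-s}$. There are at most $2^{tQ^2}$ subspaces of each dimension $j\le t$, so $s\ge Q^4$ allows a union bound over them.

A multiset of subspaces is \emph{$j$-sparse} if every $j$-subspace lies in at most $Q^{O(1)}$ of its members. Signed multisets are counted with absolute multiplicities.

Consider a sequence of \emph{tasks}. Each has $Q^{O(1)}$ small subspaces of $U$ as \emph{roots}. It is performed by choosing a tuple $\mathbf v$ of prescribed length $O(m)$. Its \emph{regions} are then the spaces $X+\langle\mathbf v\rangle$, where $X$ runs over its roots. A rule, which may depend on earlier choices, says which tuples are \emph{valid}.

\begin{lemma}\label{lem:task}
Let $0\le j\le t$. Suppose that the roots have dimension at least $j$ and together form a $j$-sparse multiset. There is a constant $c$, independent of the rule, with the following property. If at least half of all tuples are valid whenever no $j$-subspace lies in more than $Q^c$ earlier regions, then all tasks can be performed validly so that no $j$-subspace lies in more than $Q^c$ regions.
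\end{lemma}

\begin{proof}
Choose each tuple uniformly among the valid ones, and stop if the bound is exceeded. Fix a $j$-subspace $J$. At most $Q^{O(1)}|U|^{j-i}$ roots meet $J$ in dimension $i$. By \eqref{eq:hit}, the conditional probabilities that a task has a region containing $J$ are bounded by numbers with sum $Q^{O(1)}$. Each task has $Q^{O(1)}$ regions. Chernoff's bound and a union bound over $J$ finish the proof.
\end{proof}

\subsection{Signed solutions and solutions with multiplicities}

\begin{lemma}\label{lem:dec}
There is a positive integer $N\le Q^{O(1)}$ such that, for every $r$-subspace $T$ of a $(k+r)$-space $W$, the vector $NT$ is the boundary of an integer combination of blocks in $W$ with coefficients of size $Q^{O(1)}$.
\end{lemma}

\begin{proof}
Give weight $w_j$ to the blocks meeting $T$ in dimension $j$, for $0\le j\le r$. An $r$-subspace meeting $T$ in dimension $l$ receives weight $\sum_{j\ge l}a_{lj}w_j$, where $0\le a_{lj}\le\kappa$ and $a_{ll}>0$. Take $N=\prod_la_{ll}$ and apply Cramer's rule.
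\end{proof}

Let $N_p$ be the largest power of $p$ dividing $N$. For a subspace $Z\subseteq U$ let $\Lambda_Z$ be the group generated by the boundaries of the blocks disjoint from $Z$.

\begin{lemma}\label{lem:div}
Let $y$ be divisible.
\begin{enumerate}
\item[(a)] Let $\dim E\ge(r+1)k$, with $E$ disjoint from every $T$ in the support of $y$. Then some $q^ay$ is the boundary of an integer combination of blocks, each lying in one of the spaces $T+E$.
\item[(b)] Let $\dim U/Z\ge(r+1)^2k$, with $Z$ disjoint from every $T$ in the support of $y$. Then $N_py\in\Lambda_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\Z[1/q]$. Let $\partial_jB$ be the sum of the $j$-subspaces of $B$. Let $Y$ be a $k$-subspace and $J$ a $j$-subspace disjoint from it, where $j\le r$. We first find a combination $O_Y(J)$ of blocks in $J+Y$ with
\begin{equation}\label{eq:op}
\partial_jO_Y(J)=J+\sum_{R\subsetneq J}h(R),
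\end{equation}
where $h(R)$ is a combination of $j$-subspaces of $R+Y$ depending only on $R,Y,j$.

Let $X$ run over the subspaces of codimension at most $j$ in $Y$. Define integers $b(X)$ recursively by $\sum_{X'\subseteq X}b(X')=1$. For $f\in\Hom(J,Y)$, sum a nontrivial additive character of $\F_q$ at $\operatorname{tr}(gf)$ over all $g\in\Hom(Y,J)$. Inserting $1=\sum_{X\subseteq\ker g}b(X)$ shows that $\sum_{X\supseteq\im f}b(X)|X|^{-j}$ is $1$ for $f=0$ and $0$ otherwise. Choose a $(k-j)$-subspace $X^\circ$ of each $X$ and put
\[
O_Y(J)=\sum_Xb(X)\,|X|^{-j}|X^\circ|^{-j}\sum_{f\in\Hom(J,X)}\bigl(\operatorname{graph}(f)\oplus X^\circ\bigr).
\]
Among the $j$-subspaces disjoint from $Y$ only $J$ survives in $\partial_jO_Y(J)$, with coefficient $1$. Any other $j$-subspace projects onto some $R\subsetneq J$, and its coefficient does not depend on the choice of $J\supset R$. This proves \eqref{eq:op}.

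Now let $E=Y_0\oplus\dots\oplus Y_r$ with $\dim Y_j=k$. Suppose that some subspaces are called \emph{low}, in such a way that all subspaces of $R+E$ are low if $R$ is. Suppose that the non-low members $T$ of the support of $y$ are disjoint from $E$. We claim that subtracting boundaries of blocks in these spaces $T+E$ makes the whole support low.

For $j=0,\dots,r$ in turn, assume that the degrees vanish at all non-low subspaces of dimension less than $j$. Let $d_jz_J$ be the degree at a non-low $j$-subspace $J$, and subtract $\sum_Jz_J\partial O_{Y_j}(J)$. This is defined, because every $J$ with $z_J\ne0$ lies in some $T+Y_0+\dots+Y_{j-1}$. If $R$ is low, then $h(R)$ has low support. If $R$ is not low, neither is any $J\supset R$, so $\sum_{J\supset R}z_J=0$. By \eqref{eq:op} the degrees now vanish at all non-low $j$-subspaces, and hence at all smaller non-low subspaces. The case $j=r$ is the claim.

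Part (a) is the case in which nothing is low. For (b) take $E_1,\dots,E_{r+1}$ of dimension $(r+1)k$, independent modulo $Z$. In round $s$ call a subspace low if its dimension modulo $Z+E_1+\dots+E_s$ is at most $r-s$. After round $s-1$, a non-low $T$ in the support has the same dimension modulo $Z+E_1+\dots+E_{s-1}$ as modulo $Z+E_1+\dots+E_s$. So it is disjoint from $Z+E_s$. The claim applies with $E_s$ and uses only blocks disjoint from $Z$. In round $r+1$ nothing is low, so some $q^ay$ lies in $\Lambda_Z$. Since $Ny\in\Lambda_Z$ by Lemma~\ref{lem:dec}, we get $N_py\in\Lambda_Z$.
\end{proof}

We next describe an \emph{exchange procedure} for a $j$-sparse multiset of blocks, where $j\in\{r-1,r\}$. Suppose that some of the pairs $(B,T)$, with $T$ an $r$-subspace of the block $B$, are divided into groups. All pairs in a group have the same $T$. There are two rounds of tasks.

In the first round each group is a task, with its blocks as roots. It chooses $k-r$ vectors. Together with $T$ they span a block, the \emph{hub} of the group. They must be independent modulo $B+H$ for each block $B$ of the group and each hub $H$ given to $B$ earlier.

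In the second round each block $B$ is a task. If its hubs are $H_T$, its roots are $B$ and the spaces $B+H_T$. It chooses a basis of a space $E\oplus E'$ with $\dim E=m$ and $\dim E'=m-k+r$, independent modulo every $B+H_T+H_{T'}$.

In both rounds we require genericity for all roots and for a family specified in each application. If that family is $\varepsilon$-bounded with $\varepsilon+1/|U|\le Q^{-c}$ for a large constant $c$, then \eqref{eq:gen} and Lemma~\ref{lem:task} provide such choices with $j$-sparse regions.

\begin{lemma}\label{lem:ex}
For each $B$ there is a sum of trades in its regions of the form
\[
(B+\cN_B)-\Bigl(\sum_TH_T+\cP_B\Bigr),
\]
in which both brackets are packings. Each block of $\cN_B\cup\cP_B$ meets $B$ in dimension at most $r$. It lies in a region of the task $B$, and meets the root of that region inside $B$ or inside a hub $H_T$.
\end{lemma}

\begin{proof}
Start with the trade $C_r(B,E)-(x^{q^r}+C_r(B,E))$. The zero codeword is $B$, and all other blocks meet $B$ in dimension at most $r$. For each $T$ with a hub let $B_T$ be the block of the second coset containing $T$. Then $B_T\cap B=B_T\cap H_T=T$.

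Take an isomorphism $B_T\to H_T$ fixing $T$ pointwise and write it as $x\mapsto x+f_T(x)$. The space $E_T=\im f_T\oplus E'$ has dimension $m$. Add the trade $C_r(B_T,E_T)-(f_T+C_r(B_T,E_T))$. This cancels $B_T$ and introduces $H_T$.

This trade lies in $W_T=B_T+H_T+E'$. By independence, $W_T$ meets $B+E$ in $B_T$, meets $B+H_T$ in $H_T$, and meets $W_{T'}$ in $(B_T\cap B_{T'})+E'$ for $T'\ne T$. The last space has no $r$-subspace disjoint from $E'$, so the trades for $T$ and $T'$ have no $r$-subspace in common. All assertions follow.
\end{proof}

A \emph{host of quality $c$} is a triple $(U,Z,\cF)$, where $Z\subseteq U$ has codimension at least $cm$ and $\cF$ is a $Q^{-c}$-bounded family whose members have dimension at least $r$. A subspace is \emph{free} if it is disjoint from $Z$ and contains no member of $\cF$. We write $G$ for the set of free $r$-subspaces, and $\cF^+$ for $\cF$ together with the $1$-subspaces of $Z$. The family $\cF^+$ is $2Q^{-c}$-bounded.

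\begin{lemma}\label{lem:multi}
There is a constant $c_0$ such that the following holds in every host of quality $c_0$. Let $h\ge Q^{c_0}$, and let $b\in\Lambda_Z$ be supported on $G$ with $|b_T-h|\le Q^{-c_0}h$ for all $T\in G$. Then $b$ is the boundary of a multiset of free blocks.
\end{lemma}

\begin{proof}
We first find an $r$-sparse family of blocks disjoint from $Z$ whose boundaries generate $\Lambda_Z$ modulo $N$. Let $\nu$ be the number of $r$-subspaces disjoint from $Z$, and put $\Delta=\lceil2\kappa^2\log_2(2N)\rceil$. As long as possible, add a block that enlarges the generated subgroup of $(\Z/N)^\nu$ and has no $r$-subspace lying in $\Delta$ chosen blocks.

At most $\nu\log_2N$ blocks are chosen, so at most $\nu/(2\kappa)$ of the $r$-subspaces lie in $\Delta$ of them. Hence the subgroup contains $\partial B$ for at least half of the blocks $B$ disjoint from $Z$. The stabilizer of $Z$ in $GL(U)$ is transitive on these blocks, and there are at most $2^{Q^2}$ of them. So the union of $Q^3$ random images of our family works with positive probability.

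Apply the exchange procedure to this family, with genericity for $\cF^+$. For each $r$-subspace $T\in\cF$, all pairs $(B,T)$ form one group. The blocks of $\cN_B\cup\cP_B$ are free. Indeed, a member of $\cF^+$ in one of them lies in $B$ by genericity, so it is an $r$-subspace with a hub. This is excluded because both brackets in Lemma~\ref{lem:ex} are packings.

Express $b$ modulo $N$ by the generators and replace each $B$ by $\sum_TH_T+\cP_B-\cN_B$. The hub $H_T$ gets a coefficient congruent to $b_T=0$. Reducing all coefficients to $[0,N)$ gives an $r$-sparse multiset $z$ of free blocks with $\partial z\equiv b\pmod N$.

Take $\eta=Q^{-O(1)}$ small in terms of the constants in Lemma~\ref{lem:dec}, then $\mu=Q^{O(1)}$ large, and then $c_0$ large. By \eqref{eq:gen} and Chernoff's bound, a random selection of free $(k+r)$-subspaces can be made so that each $T\in G$ lies in $\mu_T$ of them, with $|\mu_T-\mu|\le\eta\mu$. In each selected space give every block the weight $w=N\lfloor h/(N\kappa\mu)\rfloor$.

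The error $b_T-(\partial z)_T-w\kappa\mu_T$ is a multiple of $N$ of size at most $2\eta h$. Divide it as evenly as possible, in multiples of $N$, among the $\mu_T$ selected spaces through $T$. Correct each part by Lemma~\ref{lem:dec}. Within each space the weights change by at most $Q^{O(1)}\eta h/\mu\le w$, so they remain nonnegative. Adding $z$ gives the multiset.
\end{proof}

\subsection{Two algebraic constructions}

\begin{lemma}\label{lem:approx}
For every constant $c$ there is a constant $c'$ such that every space $U$ of dimension at least $c'm$ has a packing that misses a proportion at most $Q^{-c}$ of the $r$-subspaces.
\end{lemma}

\begin{proof}
Put $\gamma=1/(2t+4)$. Let $\dim B=d\ge k$ and $\dim S=M\ge k$. We claim that some packing of blocks in $B\oplus S$, all disjoint from $S$, misses a proportion at most $q^{\gamma(2d+k-M)}$ of the $r$-subspaces disjoint from $S$. If $d=k$, plain lifting misses none. We use induction on $M$ and may assume $M\ge2d+k$.

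Let $E=\F_{q^d}$, let $E_0\subseteq E$ have dimension $k$, and write $S=E_0\oplus E\oplus S'$. For $P,P'\in C_r(B,E)$ let $a$ be the coefficient of $x$ in $P'$, and put
\[
B_{P,P'}=\bigl\{(x,\,P(x)+ax^{q^r},\,P'(x)):\ x\in B,\ P(x)+ax^{q^r}\in E_0\bigr\}.
\]
These spaces have dimension at least $k$. Each lift in $B\oplus E_0\oplus E$ of an $r$-subspace $T\subseteq B$ lies in exactly one of them: interpolate $P'$ first, and then $P$.

Let $k+j$ be the dimension of this space for a random lift of $T$. Given the values of $P(x)+ax^{q^r}$ on $T$, the coefficient $a$ is uniform. Hence the value at any $x\notin T$ is uniform in $E$. So $\mathbb E\,q^{k+j}\le q^r+q^k$, and
\[
\mathbb E\bigl[q^{2\gamma(k+j)}1_{j\ge1}\bigr]\le q^{2\gamma(k+1)}\,\mathbb E[q^j-1]\le q^{2\gamma(k+1)+r-k}\le1.
\]
Applying the induction hypothesis to each $B_{P,P'}\oplus S'$, where $\dim S'\ge M-2d\ge k$, proves the claim.

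Finally write $U=B\oplus S$ with $d=\lfloor\dim U/4\rfloor$. A proportion at most $q^{r-d}$ of all $r$-subspaces meets $S$, and the lemma follows.
\end{proof}

From now on $L$ is the field of order $Q^{2t+1}$. Thus $|L|>\kappa^2\ge2\kappa$.

\begin{lemma}\label{lem:holes}
Let $a_1,\dots,a_\kappa\in L$ be distinct, let $Y_0$ be a $1$-dimensional $L$-subspace of $Y=L^d$, and let $h\le|L|^{d-8}$. Let $\ell_{i,s}$, for $1\le i\le\kappa$ and $1\le s\le h$, be pairwise distinct cosets of $Y_0$. Then there is a family of maps $x\mapsto u+xv$ from $L$ to $Y$ such that, for each $i$, their values at $a_i$ run exactly once through $Y\setminus\bigcup_s\ell_{i,s}$.
\end{lemma}

\begin{proof}
Consider the following maps to $L^3$:
\begin{align*}
x&\mapsto(x\alpha,\,(\beta-x)\alpha,\,\beta-x)&&(\alpha,\beta\ne0),\\
x&\mapsto(\alpha,\,-\alpha,\,-x)&&(\alpha\ne0),\\
x&\mapsto(y_1+xy_2/y_3,\,y_2,\,y_3)&&(y_3\ne0,\text{ and }y_1\ne0\text{ or }y_2=0).
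\end{align*}
Without the condition on $y_1,y_2$, the third family would cover $\{y_3\ne0\}$ once for every $x$. The omitted maps have the values $(x\alpha,\beta\alpha,\beta)$ with $\alpha,\beta\ne0$. The first two families supply exactly these values, together with the points $(\alpha,0,0)$ if $x\ne0$ and the points $(\alpha,-\alpha,0)$ if $x=0$, where $\alpha\ne0$.

A change of coordinates gives the following \emph{switch}. Let two affine lines $\ell,\ell^*$ meet in a point $z$ and span the plane $\Pi$. Let $\Omega\supset\Pi$ be an affine $3$-space. Then some family of maps covers $(\Omega\setminus\Pi)\cup(\ell^*\setminus z)$ once at $a_i$, and covers $(\Omega\setminus\Pi)\cup(\ell\setminus z)$ once at every other $x$.

Next choose distinct cosets $\ell'_1,\dots,\ell'_h$ of $Y_0$, and two affine $3$-spaces $\Omega_{i,s}\ne\Omega'_{i,s}$ through the plane spanned by $\ell_{i,s}$ and $\ell'_s$. We want the sets $(\Omega_{i,s}\cup\Omega'_{i,s})\setminus\ell'_s$ to be disjoint from each other and from $\ell'_1,\dots,\ell'_h$.

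For this, work in $Y/Y_0$ and treat $s=1,\dots,h$ in turn. Choose the point $\ell'_s$ and $2\kappa$ directions $w$ at random. The new points have the form $\ell_{i,s}+\alpha(\ell'_s-\ell_{i,s})+\beta w$ with $(\alpha,\beta)\ne(0,0)$, and there are at most $|L|^3$ of them. Apart from the intended coincidences at $\ell'_s$, each equals a given other new, earlier or prescribed point with probability at most $|L|^{1-d}$. The failure probability is at most $h|L|^{7-d}<1$.

For each $(i,s)$ take a line $\ell^*$ meeting $\ell_{i,s}$ in $z$ and $\ell'_s$ in $z'$. At $a_i$, switch from $\ell_{i,s}$ to $\ell^*$ in $\Omega_{i,s}$ and from $\ell^*$ to $\ell'_s$ in $\Omega'_{i,s}$. Inside the plane, the two families cover $\ell'_s\cup(\ell^*\setminus\{z,z'\})$ at $a_i$, and $\ell_{i,s}\cup(\ell^*\setminus\{z,z'\})$ elsewhere. Taking all $i$, the line $\ell'_s$ is covered once at each of $a_1,\dots,a_\kappa$. Add the constant maps for all points of $Y$ that were not involved.
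\end{proof}

\subsection{Decomposing lifts}\label{sec:lift}

\begin{proposition}\label{prop:basic}
There are constants $c,d$ with the following property. Let $(U,Z,\cF)$ be a host of quality $c$ such that $G$ is divisible and $(2t+1)m$ divides $\dim U/Z$. Let $\dim S=(d+1)\dim U/Z$. Then the lifts of $G$ in $U\oplus S$ can be decomposed into lifts of free blocks.
\end{proposition}

\begin{proof}
Identify $U/Z$ with a field $F\supseteq L$, and $S$ with $F\oplus F^d$. Powers $x^{q^j}$ refer to the image of $x$ in $F$. We choose constants $c_1$, $d$, $c$ in this order, each large in terms of $c_0$ and the earlier ones. Put
\[
\varepsilon=Q^{-c_1},\qquad\lambda=|L|^{d-1},\qquad h=|L|^{d-8}.
\]

\emph{Step 1: a packing with bounded leave.} For each $a\in F$ take an independent random $GL(U)$-image of the packing of Lemma~\ref{lem:approx}. Let $D_a$ consist of its free blocks. By \eqref{eq:gen}, a given $T\in G$ is missed by $D_a$ with probability at most $\varepsilon/6$. So we may assume that each $T\in G$ is missed for at most $\varepsilon|F|$ values $a$.

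In $U_1=U\oplus F$ let $G_1$ and $\cF_1$ be the sets of lifts of $G$ and $\cF$, and put $Z_1=Z\oplus F$. Let $D$ consist of the graphs of the maps $\sum_{j<r}y_jx^{q^j}$ with $y_j\in F$ and $y_{r-1}=a$, over all $B\in D_a$ and $a\in F$. This is a packing.

Its leave $\cL=G_1-\partial D$ is $\varepsilon$-bounded. Indeed, if a map $T\to F$ is prescribed on a hyperplane of $T$, then $y_{r-1}$ runs once through $F$ as the remaining value does. So $(U_1,Z_1,\cF_1\cup\cL)$ is a host of quality $c_0$, and its set of free $r$-subspaces is $\partial D$.

\emph{Step 2: a solution with multiplicities.} Extend each $T\in\cL$ to a block $\lambda$ times, using independent random tuples conditioned to be generic for $(\cF_1\cup\cL)^+$. Let $z$ be the resulting multiset. For $i<r$, an $i$-subspace lies in at most $\varepsilon|U_1|^{r-i}$ members of $\cL$. By \eqref{eq:hit}, the expected value of $\partial z$ at a member of $\partial D$ is at most $Q^{O(1)}\varepsilon\lambda$. By Chernoff's bound we may assume that all these values are at most $Q^{-c_0}h$.

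The vector
\[
b=\lambda G_1-(\lambda-h)\partial D-\partial z
\]
vanishes on $\cL$ and lies in $\Lambda_{Z_1}$ by Lemma~\ref{lem:div}(b). Lemma~\ref{lem:multi} applies to it. Adding $z$ to the resulting multiset gives a multiset of \emph{cross blocks}. Each member of $\cL$ lies in exactly $\lambda$ of them, and each member of $\partial D$ in exactly $h$. Each cross block is a lift of a free block and contains at most one member of $\cL$.

\emph{Step 3: spreading.} A lift of $T\in G_1$ in $U_1\oplus F^d$ is the graph of a unique map $\sum_{j<r}y_jx^{q^j}$ with $y_j\in F^d$. Define its \emph{color} as $\operatorname{Tr}_{F/L}(y_{r-1})\in Y=L^d$.

Let $B\subseteq U_1$ be a block disjoint from $Z_1$ and let $g\in\Hom(B,F)$. For an $r$-subspace $T\subset B$, interpolate $g|_T$ by a codeword, and let $a_T\in L$ be the trace of its coefficient of $x^{q^{r-1}}$. For $T\ne T'$ these coefficients are different $F$-linear functions of $g$. To see this, take $g$ vanishing on $T'$ and on a hyperplane of $T$, but not on $T$. So $a_T=a_{T'}$ for a proportion $1/|L|$ of all $g$. We fix $g$ so that all $a_T$ are distinct.

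For $u,v\in Y$ let $B(u,v)$ be the set of graphs over $B$ of the maps
\[
x\mapsto\sum_{j<r}y_jx^{q^j}+g(x)v,\qquad\operatorname{Tr}_{F/L}(y_{r-1})=u.
\]
For each $T\subset B$ it covers exactly the lifts of $T$ of color $u+a_Tv$, once each.

Fix a $1$-dimensional subspace $Y_0\subset Y$, so that $|Y/Y_0|=\lambda$. For each cross block $B$ in turn we choose $u,v$ and use the sets $B(u+y,v)$ with $y\in Y_0$. This occupies one coset of colors at each $T\subset B$. We require that the $\lambda$ cosets occupied at any $T\in\cL$ are distinct, and that the $\kappa h$ cosets occupied at the $r$-subspaces of any one block of $D$ are distinct.

To achieve this, prescribe an unused coset at the member of $\cL$ in $B$, if there is one, and otherwise choose $u,v$ at random. Each of the other cosets, and the difference of any two of them, is uniform in $Y/Y_0$. The failure probability is at most $\kappa^2(h+1)/\lambda<1$.

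Now all lifts of $\cL$ are covered. For each $B\in D$, Lemma~\ref{lem:holes} gives pairs $(u,v)$ such that the sets $B(u,v)$ cover exactly the remaining lifts of $\partial B$.
\end{proof}

In Proposition~\ref{prop:basic} the space $S$ is larger than $U/Z$. We now show that a small $S$ is enough.

\begin{proposition}\label{prop:lift}
There is a constant $c$ with the following property. If $(U,Z,\cF)$ is a host of quality $c$, the set $G$ is divisible and $\dim S\ge cm$, then the lifts of $G$ in $U\oplus S$ can be decomposed into lifts of free blocks.
\end{proposition}

\begin{proof}
We use induction on $r$. For strength $0$ the statement only asks for one free block, which exists by \eqref{eq:gen}. Let $c'$ be an integer that serves for all smaller strengths and for Proposition~\ref{prop:basic}.

Take spaces $S_r,\dots,S_1$ of dimension $c'm$. Let $f=O(m)$ be a multiple of $(2t+1)m$, with $f/m$ large in terms of $c'$. Take $S_0$ of dimension $(d+1)f$, and let $c$ be larger still. Choose $Z'\supseteq Z$ of codimension $f$ in $U$. Put $V_{r+1}=U$ and $V_i=V_{i+1}\oplus S_i$. Let $Z_i$ be the preimage of $Z'$ in $V_i$. The \emph{depth} of $X\subseteq V_i$ is $\dim(X\cap Z_i)$.

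Starting with $P_{r+1}=\emptyset$, we construct packings $P_i$ in $V_i$ for $i=r,\dots,0$. The blocks of $P_i$ will be lifts of free blocks and have depth at least $i$. They will cover all lifts of $G$ of depth at least $i$. Plain lifting of $P_0$ to $U\oplus S$ then finishes the proof.

To obtain $P_i$, first lift $P_{i+1}$ plainly to $V_i$. Then consider in turn the $i$-subspaces $A\subseteq Z_i$ that are lifts of free subspaces. Let $A'$ be the image of $A$ in $V_{i+1}$. Let $\cF^*$ be the family in $V_{i+1}$ consisting of
\begin{itemize}
\item the lifts of $\cF$,
\item the $r$-subspaces of depth at most $i$ covered by $P_{i+1}$,
\item the $r$-subspaces of depth less than $i$ in the images of the blocks chosen for earlier $i$-subspaces.
\end{itemize}
If a block contains an $(r-1)$-subspace $R$ of smaller depth than its own, it contains $R+\langle z\rangle$ for some $z\notin R$ in the preimage of $Z'$. A packing has at most one block for each such $z$. Also, an $(r-1)$-subspace of $V_{i+1}$ has at most $|S_i|^t$ lifts in $V_i$. The third family is empty for $i=0$. It follows that $\cF^*$ is $(Q^{-c}+2Q^{1+(t+1)c'}q^{-f})$-bounded.

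Put $\cF_A=\{(X+A')/A':X\in\cF^*\}$. By the argument for \eqref{eq:gen}, this changes the bound by a factor $Q^{O(1)}$ that does not depend on $f$ or $c$. So $(V_{i+1}/A',Z_{i+1}/A',\cF_A)$ is a host of quality $c'$ for strength $r-i$ and block dimension $k-i$.

All lifts of $G$ of depth greater than $i$ are covered by $P_{i+1}$. Hence the free $(r-i)$-subspaces of this host correspond exactly to the lifts of $G$ through $A'$ that $P_{i+1}$ does not cover. They form a divisible set, because the uncovered lifts of $G$ do.

We have $V_i/A\cong(V_{i+1}/A')\oplus S_i$. Apply the induction hypothesis if $i\ge1$ and Proposition~\ref{prop:basic} if $i=0$. This gives blocks through $A$ that cover the remaining lifts of $G$ through $A$, once each. Their images contain no member of $\cF^*$, so they share no $r$-subspace with earlier blocks. If two of them shared an $r$-subspace $T$, they would share $T+A$, and hence an $r$-subspace through $A$. So we still have a packing.
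\end{proof}

\subsection{Bundles and their shadows}

We return to strength $t$ and $V=\F_q^n$. The numbers $N$ and $N_p$ now belong to $t$ and $k$. Let $c$ be an integer that serves in Proposition~\ref{prop:lift} for all strengths $r\le t$ and satisfies $Q^c\ge N$. Write $V=U\oplus S$, where
\[
S_{-1}\subset S_0\subset\dots\subset S_t=S,\qquad\dim S_{-1}=(t+3)m,\qquad\dim S_i/S_{i-1}=(c+1)m.
\]
Thus $S$ is small. We assume $n\ge C_0m$, where the constant $C_0$ is chosen last. Then every quantity $Q^{O(1)}/|U|$ below is as small as required.

Let $\bar X$ be the projection of a subspace $X$ to $U$. The \emph{level} of $X$ is $\dim(X\cap S)$. A family in $V$ is called $j$-sparse if the multiset of its projections is. Let $\Gamma_i$ be the group of maps $u+s\mapsto u+\tau(u)+s$ with $\tau\in\Hom(U,S_i)$.

Fix independent $m$-subspaces $M_0,\dots,M_t$ of $S_{-1}$. For $K\subseteq S$ with $\dim K\le t$, let $I(K)$ be the set of those $j$ for which
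\[
K\cap(M_0+\dots+M_j)=K\cap(M_0+\dots+M_{j-1}).
\]
Put $M_K=\bigoplus_{j\in I(K)}M_j$. Then $M_K\cap K=0$ and $\dim M_K\ge m$. Moreover $A\subseteq K$ implies $I(K)\subseteq I(A)$.

Let $B$ be a block of level $i\le t$, and let $A=B\cap S$. Write $A+S_{i-1}=A\oplus M_A\oplus M'$, so that $\dim M'\ge m$. A \emph{bundle} $\beta$ over $B$ is the set of graphs of the maps $P'+\sum_{j\in I(A)}P_j$, where $P'\in C_t(B,M')$ and $P_j\in C_t(B,M_j)$ all vanish on $A$. It contains $B$ and has $Q^{O(1)}$ blocks, all meeting $S$ in $A$.

Write $\partial\beta=\tp\beta+\sh\beta$, where the \emph{top} has level $i$ and the \emph{shadow} has level less than $i$. The top is the set of all $t$-subspaces $T\subseteq B+S_{i-1}$ with $T\cap S=A$. It is a union of $\Gamma_{i-1}$-orbits.

We shall cover the $t$-subspaces in order of decreasing level. The next lemma puts the damage done to lower levels into a form that can be repaired there.

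\begin{lemma}\label{lem:shadow}
Let $1\le i\le t$ and $r=t-i$. Let $\cB$ be an $r$-sparse signed multiset of bundles of level $i$. Suppose that $\tp\cB\equiv1\pmod{N_p}$ at every $t$-subspace of level $i$. Then
\[
\sh\cB=\partial\Phi+N_p\Upsilon,
\]
where $\Phi$ and $\Upsilon$ are $r$-sparse integer vectors of level less than $i$, and $\Upsilon$ is $\Gamma_{i-1}$-invariant.
\end{lemma}

\begin{proof}
Throughout, $\omega$ denotes a $\Gamma_{i-1}$-orbit of $t$-subspaces of level $i$. Its members have a common intersection $A$ with $S$, and a common projection $\bar\omega$ of dimension $r$.

\emph{Step 1: avoiding a subspace $K\subseteq S$ with $\dim K\le t$.} Call a subspace \emph{$K$-low} if it meets $K$ in dimension less than $i$. Write $x\sim_K0$ if a multiple of $x$ by an integer prime to $p$ is an integer combination of boundaries of $K$-low blocks. Call $x$ \emph{$M$-saturated} if its coefficient at $T$ depends only on $T+M$. Let $M\subseteq S$ with $M\cap K=0$ and $\dim M\ge k$. We claim:
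\begin{equation}\label{eq:sat}
\text{if $x$ is $M$-saturated and has $K$-low support, then $x\sim_K0$.}
\end{equation}

Let $X=T+M$ with $T$ in the support. Some $t$-subspace $T'$ with $T'+M=X$ contains $X\cap K$, so $X$ is $K$-low. By M\"obius inversion, the sum of all $T'$ with $T'+M=X$ is an integer combination of the sums of all $t$-subspaces of $X'$, where $M\subseteq X'\subseteq X$. Such a sum, multiplied by $\gauss{\dim X'-t}{k-t}$, is the boundary of the set of all blocks in $X'$. This proves \eqref{eq:sat}.

If $A\subseteq K$, let $\omega^K$ be the set of all $t$-subspaces $T'$ with $T'+M_K=T+M_K$ for some $T\in\omega$. Otherwise put $\omega^K=0$. In the first case $(T+M_K)\cap K=A$, and the members of $\omega^K$ containing $A$ are those of $\omega$. So in both cases $\psi_K(\omega)=\omega-\omega^K$ has $K$-low support. For a bundle $\beta$ of level $i$, an $r$-subspace $R\subseteq U$ and $K'\subseteq K$ we have
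\begin{equation}\label{eq:K}
\sh\beta+\sum_{\omega\subseteq\tp\beta}\psi_K(\omega)\sim_K0,\qquad
\sum_{\bar\omega=R}\psi_K(\omega)\sim_K0,\qquad
\psi_K(\omega)-\psi_{K'}(\omega)\sim_{K'}0.
\end{equation}

The second and third vectors are $M_K$-saturated, so \eqref{eq:sat} applies to them. The first equals $\partial\beta-\sum\omega^K$. If $A\not\subseteq K$, all blocks of $\beta$ are $K$-low and we are done. If $A\subseteq K$, enlarge $\beta$ to $\hat\beta$ by dropping the condition $P_j(A)=0$ for $j\in I(K)$. The added blocks are $K$-low and $\partial\hat\beta$ is $M_K$-saturated. So \eqref{eq:sat} applies to $\partial\hat\beta-\sum\omega^K$. The blocks used for the three relations lie in $B+S$, $R+S$ and $\bar\omega+S$, respectively.

\emph{Step 2: avoiding $S$.} For a small space $W\supseteq S$ with $\dim\bar W\ge k+t$, let $\Lambda(W)$ be generated by the boundaries of the blocks in $W$ of level less than $i$. Write $x\sim x'$ in $W$ if a multiple of $x-x'$ by an integer prime to $p$ lies in $\Lambda(W)$. By Lemma~\ref{lem:dec}, every $x$ in $W$ of level less than $i$ satisfies $Nx\in\Lambda(W)$, and hence $N_px\sim0$.

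Let $E\subseteq U$ with $\dim E=\dim S$. For $f\in C_{t+1}(S,E)$ put $g_f(u+s)=u+f(s)+s$. If $\bar X\cap E=0$, then $g_fX\cap S=X\cap\ker f$. For a $t$-subspace $T$, the space $g_fT$ depends only on the restriction of $f$ to a subspace of dimension at most $t$. So all coefficients of $\sum_fg_fT$ are multiples of $|E|$, and thus of $N_p$. Therefore, if $x$ has level less than $i$ and lies in a small space $W\supseteq S$ with $\bar W\cap E=0$, then
\begin{equation}\label{eq:move}
x\sim-\sum_{f\ne0}g_fx\qquad\text{in }W+E.
\end{equation}

For $f\ne0$ we have $\dim\ker f\le t$. For $E$ disjoint from $\bar\omega$ we may thus define
\[
\Psi_E(\omega)=\sum_{f\ne0}g_f\psi_{\ker f}(\omega),
\]
a vector of level less than $i$. From \eqref{eq:K} and \eqref{eq:move} we get
\begin{equation}\label{eq:S}
\sh\beta\sim\sum_{\omega\subseteq\tp\beta}\Psi_E(\omega),\qquad
\sum_{\bar\omega=R}\Psi_E(\omega)\sim0,\qquad
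\Psi_E(\omega)\sim\Psi_{E'}(\omega).
\end{equation}
These hold in $\bar B\oplus E\oplus S$, $R\oplus E\oplus S$ and $\bar\omega\oplus E\oplus E'\oplus S$, whenever these sums are direct. For the last relation, both sides are equivalent to $-\sum_{f,f'\ne0}g_fg_{f'}\psi_{\ker f\cap\ker f'}(\omega)$, because $g_f$ and $g_{f'}$ commute.

\emph{Step 3: the other primes.} Write $x\approx x'$ in $W$ if $x-x'$ is the sum of a member of $\Lambda(W)$ and $N_p$ times a $\Gamma_{i-1}$-invariant integer vector in $W$ of level less than $i$. Choose $0\le e<N$ with $e\equiv1\pmod{N_p}$ and $e\equiv0\pmod{N/N_p}$. Then $x\sim0$ implies $ex\approx0$.

For $\tau\in\Gamma_{i-1}$ the vector $\sh\beta-\tau\sh\beta=\partial(\beta-\tau\beta)$ is divisible. By Lemma~\ref{lem:div}(a), its product with a power of $q$ lies in $\Lambda(\bar B\oplus E\oplus S)$. Sum over the restrictions of $\Gamma_{i-1}$ to $B+S$, whose number is a power of $q$. This gives $q^a\sh\beta\approx0$ for some $a$. Since also $N\sh\beta\approx0$, we get $N_p\sh\beta\approx0$. Hence $\sh\beta\approx e\sh\beta$ in $\bar B\oplus E\oplus S$.

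\emph{Step 4: summation.} By Lemma~\ref{lem:task}, choose for every $r$-subspace $R\subseteq U$ a space $E_R$ disjoint from $R$. Then choose for every bundle $\beta$ of $\cB$ a space $E_\beta$ disjoint from $\bar B$ and from each $R+E_R$ with $R\subseteq\bar B$. All these spaces have the dimension of $S$, and all regions together are $r$-sparse. By Step~3 and \eqref{eq:S},
\[
\sh\beta\approx e\sum_{\omega\subseteq\tp\beta}\Psi_{E_\beta}(\omega),\qquad e\Psi_{E_\beta}(\omega)\approx e\Psi_{E_{\bar\omega}}(\omega).
\]
Let $y_\omega$ be the coefficient of $\omega$ in $\tp\cB$. As $y_\omega\equiv1\pmod{N_p}$, we also have $e\sum_{\bar\omega=R}y_\omega\Psi_{E_R}(\omega)\approx0$ for each $R$.

Thus $\sh\cB$ is a sum of vectors $x_W$ over an $r$-sparse family of small spaces $W$. Each $x_W$ has coefficients of size $Q^{O(1)}$ and satisfies $x_W\approx0$ in $W$. The space $W$ has $Q^{O(1)}$ subspaces of dimension $t$. Modulo $N$, the vector $x_W$ is therefore a combination of only $Q^{O(1)}$ boundaries of blocks and $N_p$-multiples of orbits, with coefficients in $[0,N)$. Lemma~\ref{lem:dec} expresses the remainder by $Q^{O(1)}$ further signed blocks in $W$ of level less than $i$. Summing over $W$ gives $\Phi$ and $\Upsilon$.
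\end{proof}

\subsection{Completing the system}

Assume that the parameters are admissible. This means that the sum $\mathbf 1$ of all $t$-subspaces of $V$ is divisible. Let $\mathbf 1_{\le i}$ be its part of level at most $i$. We proceed in stages $i=t,\dots,0$.

Before stage $i$ we have a packing $P$ of blocks of levels greater than $i$ which covers all $t$-subspaces of level greater than $i$. We also have an identity
\begin{equation}\label{eq:inv}
\mathbf 1-\partial P=\mathbf 1_{\le i}+N_p\Upsilon+\partial\Phi.
\end{equation}
Here $\Phi$ and $\Upsilon$ have level at most $i$, and $\Upsilon$ is $\Gamma_i$-invariant. Put $r=t-i$. For $i=t$ we take $P$, $\Phi$, $\Upsilon$ to be zero. For $i<t$ they will be $(r-1)$-sparse.

We treat the $Q^{O(1)}$ subspaces $A\subseteq S$ of dimension $i$ in turn. Let $\Phi_A$ be the part of $\Phi$ on the blocks through $A$. We extend the current packing by a set $D_A$ of blocks meeting $S$ in $A$, so that all $t$-subspaces through $A$ become covered. It will have the form
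\begin{equation}\label{eq:DA}
D_A=\Phi_A+\cB_A+\Theta_A,
\end{equation}
where
\begin{enumerate}
\item[(i)] $\cB_A$ is an $r$-sparse signed multiset of bundles whose top is the part of $\mathbf 1_{\le i}+N_p\Upsilon$ on the $t$-subspaces through $A$;
\item[(ii)] $\partial\Theta_A$ is the boundary of an $r$-sparse combination of blocks of level less than $i$.
\end{enumerate}
Such a set $D_A$ is automatically $r$-sparse, because an $r$-subspace of $U$ has at most $|S|^r$ lifts in $V/A$. In particular the constants do not grow from one $A$ to the next.

For $i=t$ let $D_A=\cB_A$ be a single block meeting $S$ in $A$, whose projection is disjoint from all earlier projections. A single block of level $t$ is a bundle.

Now let $i<t$. We work in $V/A$, with strength $r$ and block dimension $k-i$. Let $\pi$ be the map from $V/A$ onto $U_A=V/(A+S_i)$, and put $Z=S/(A+S_i)$. Let $\mathcal T$ be the set of $r$-subspaces of $U_A$ disjoint from $Z$.

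If $i\ge1$, let $\cF_0$ consist of the $(r+1)$-subspaces of $U_A$ that are disjoint from $Z$ and whose image in $U$ lies in the projection of a block of the current packing. If $i=0$, let $\cF_0$ be empty. The family $\cF_0$ is $Q^{O(1)}/|U|$-bounded. So is the family of $r$-subspaces of any $(r-1)$-sparse family of small spaces. This justifies the applications of Lemma~\ref{lem:task} and Proposition~\ref{prop:lift} below.

Let $\rho$ be the set of all $T/A$, where $T\supseteq A$ is an uncovered $t$-subspace. It is divisible, since $\mathbf 1-\partial P$ is. By \eqref{eq:inv} and the invariance of $\Upsilon$,
\[
\rho=\tilde y+\partial\Phi_A,
\]
where $y$ is an integer vector on $\mathcal T$ and $y-\mathcal T$ is $(r-1)$-sparse.

Over any block of $U_A$ disjoint from $Z$, the lifts of its boundary in $V/A$ can be decomposed into bundles. Lift plainly to $V/(A+S_{i-1})$, and take a bundle over a lift of each resulting block. We call this a \emph{full family} of bundles. Any one lift of the block can be prescribed in it.

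\emph{Step 1: replacing $y$ by a set.} Let $\mathcal X\subseteq\mathcal T$ consist of those $T$ with $y_T\ne1$ and of the $r$-subspaces of the images of the blocks of $\Phi_A$. For each $T\in\mathcal X$ with $y_T<0$, add to $y$ the boundaries of $-y_T$ blocks through $T$. By Lemma~\ref{lem:task} with $j=r-1$, we can choose these blocks $(r-1)$-sparse, with all their other $r$-subspaces distinct and in $\mathcal T\setminus\mathcal X$. At those subspaces the value rises from $1$ to $2$.

In the same way, and again using new $r$-subspaces, subtract $y_T$ blocks through each $T\in\mathcal X$ with $y_T>0$. Also subtract one block through each subspace whose value has risen to $2$. The result is a set $G\subseteq\mathcal T\setminus\mathcal X$ with $y=G+\partial z$, where $z$ and $\mathcal T\setminus G$ are $(r-1)$-sparse.

Let $\cB'$ consist of full families over the blocks of $z$, with their signs, and put $\Phi'=\Phi_A+\cB'$. Then $\rho=\tilde G+\partial\Phi'$. Hence $G$ is divisible. Since $G$ avoids $\mathcal X$, we have $\tilde G\subseteq\rho$, so $\partial\Phi'\ge0$.

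\emph{Step 2: separating the negative blocks.} Pair each occurrence of an $r$-subspace in a negative block of $\Phi'$ with its own occurrence of the same subspace in a positive block. Use these pairs as the groups of the exchange procedure, with $j=r-1$.

Choose the tuples in $U_A$. Require genericity for the family consisting of $\cF_0$, the set $\mathcal T\setminus G$, the $1$-subspaces of $Z$, and the $r$-subspaces of all earlier regions of both rounds. Take preimages of the tuples and form the trades of Lemma~\ref{lem:ex} in $V/A$. By the independence conditions, $\pi$ maps them onto trades of the same kind in $U_A$.

Replace each block $B$ of $\Phi'$, with its sign, by $\sum_TH_T+\cP_B-\cN_B$. The hubs cancel, and we obtain $\Phi''=\Phi'+\Theta_A$, where $\Theta_A$ is a sum of trades. The new blocks meet $B$ in dimension at most $r$. By genericity their images are therefore disjoint from $Z$ and contain no member of $\cF_0$.

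The negative blocks form a family $\cN$. It consists of the $\cN_B$ for positive $B$ and the $\cP_B$ for negative $B$. None of these contains an $r$-subspace of its own $B$. For positive $B$ this holds because $B+\cN_B$ is a packing, and for negative $B$ because all its $r$-subspaces have hubs.

By Lemma~\ref{lem:ex}, an $r$-subspace of a block of $\pi\cN$ is thus of one of two kinds. Either it lies in a region of the second round but not in its root, or it lies in a hub $H_T$ and differs from $T$. In both cases genericity shows that it belongs to $G$ and lies in no region of an earlier task. The second kind occurs only for the one positive block that uses this hub. Hence $\pi$ maps $\cN$ bijectively onto a packing whose boundary lies in $G$. This packing is $(r-1)$-sparse.

To get (ii), choose the codes in the trades as follows. For a block $B\supset A$ of $V$, the members of $C_t(B,E)$ that vanish on $A$ form a code $C_r(B/A,E)$. Here $B/A$ is embedded in $E$ by the polynomial $\prod_{a\in A}(x-a)$. With these codes, each of our trades consists of the blocks through $A$ of a trade of strength $t$ in $B\oplus E$. As $(B\oplus E)\cap S=A$, the other blocks of that trade have level less than $i$. This proves (ii).

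\emph{Step 3: filling in.} The set $G-\partial\pi\cN$ is divisible. Apply Proposition~\ref{prop:lift} to the host $(U_A,Z,\cF)$, where $\cF$ consists of $\cF_0$, $\mathcal T\setminus G$ and $\partial\pi\cN$. The kernel of $V/(A+S_{i-1})\to U_A$ has dimension at least $cm$, so the lifts of $G-\partial\pi\cN$ in $V/(A+S_{i-1})$ can be decomposed.

Take a bundle over a lift of each block of this decomposition. For each $B\in\cN$ add a full family over $\pi B$ that contains $B$. This gives a set $\cB''$ of bundles which decomposes $\tilde G$ and contains every block of $\cN$.

Therefore $D_A=\cB''+\Phi''$ has nonnegative coefficients and boundary $\rho$ in $V/A$. So it is a decomposition of $\rho$. It has the form \eqref{eq:DA}, and $\cB_A=\cB'+\cB''$ satisfies (i).

We check that the packing property is kept in $V$. A $t$-subspace $T$ of a new block either contains $A$, and was uncovered, or has $\dim\bar T>r$. In the second case it lies in no earlier block, by the definition of $\cF_0$. Two new blocks cannot share $T$, because they would share $T+A$.

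\emph{End of the stage.} After stage $0$ every $t$-subspace is covered exactly once. For $i\ge1$, subtract $\sum_A\partial D_A$ from \eqref{eq:inv}. By \eqref{eq:DA} and (i), the right side becomes
\[
\mathbf 1_{\le i-1}+N_p\Upsilon_{<i}+\partial\Phi_{<i}-\sum_A\partial\Theta_A-\sh\sum_A\cB_A,
\]
where the subscript $<i$ selects the part of level less than $i$. By (ii) and Lemma~\ref{lem:shadow}, this has the form \eqref{eq:inv} for $i-1$, with $r$-sparse data.

We have thus constructed an $S_q[t,k,n]$ for admissible parameters whenever some $m\ge k$ satisfies $C_0m\le n\le q^m$. Choose $m_0$ so that $C_0(m+1)\le2^m$ for all $m\ge m_0$. If $n\ge C_0m_0k$, then $m=\lfloor n/C_0\rfloor$ qualifies. So we may take $C(t)=C_0m_0$.

\subsection{Consequences}

For $t\ge2$, admissibility forces $n$ to grow quadratically with $k$. Put $a=k-t+1$ and $b=n-t+1$. The condition for $j=t-1$ gives $b=ax$ with an integer $x\ge2$. If $a\ge6$, Zsigmondy's theorem \cite{Zsi92} provides a prime modulo which $q$ has order $a+1$. The condition for $j=t-2$ then shows that $a+1$ divides $b$ or $b+1$. So $x\equiv0$ or $1\pmod{a+1}$, and $n\ge a(a+1)$. This exceeds $C(t)k$ for large $k$. Hence only finitely many pairs $(k,n)$ with $n<C(t)k$ are admissible for any $q$.

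Next, the triples $(t,k,n)=(2,s+1,s^2+s+1)$ and $(3,s+1,s^2+1)$ are admissible for every $q$. This follows by factoring each $q^j-1$ into cyclotomic polynomials. In the first case $s$ and $s+1$ divide $n-1$. In the second case $s$ divides $n-1$, both $s-1$ and $s+1$ divide $n-2$, and $n$ is even when $s$ is odd.

Finally, Etzion and Vardy \cite{EV11} proved that an $S_2[2,k,n]$ yields an ordinary Steiner system $S(3,2^k,2^n)$. We have now proved all parts of the main theorem.

\begin{theorem}\label{thm:main} \
\begin{enumerate}
\item
For every $t\ge1$ there is a constant $C(t)$ such that, for every prime power $q$, every $k>t$ and every $n\ge C(t)k$, a $q$-Steiner system $S_q[t,k,n]$ exists if and only if its parameters are admissible.

\item
For every $t\ge2$ there is a finite set of pairs $(k,n)$, independent of $q$, outside which $S_q[t,k,n]$ exists if and only if its parameters are admissible.

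\item
There is an $s_0$ such that $S_q[2,s+1,s^2+s+1]$ and $S_q[3,s+1,s^2+1]$, the $q$-analogs of the projective and inversive planes of order $s$, exist for every integer $s\ge s_0$ and every prime power $q$.

\item
Steiner systems $S(3,2^{s+1},2^{s^2+s+1})$ exist for all $s\ge s_0$.

\item
For all admissible parameters with $n\ge C(t)k$,
\[
A_q(n,2(k-t+1),k)=\gauss nt\Big/\gauss kt.
\]
\end{enumerate}
\end{theorem}

\section{Acknowledgement}

Besides the sources named in the introduction, the proof borrows the following ideas. Lemma~\ref{lem:dec} is the local decodability used in \cite{FLV14,KSS}. Lemma~\ref{lem:div} is a version, with control of supports, of known results on integral designs \cite{GJ73,RCS89,FY90}. The random greedy choices and the exchange procedure follow \cite{Kee14,Kee24,KSS}. The greedy generating set and the correction of weights in Lemma~\ref{lem:multi} are adapted from \cite{KSS,Kee24}. Covering subspaces in order of depth or level is modeled on the cover-down method of Glock, K\"uhn, Lo and Osthus \cite{GKLO}.

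\end{document}
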